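\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,cite}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\al}{\alpha}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\E}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\pf}{\noindent{\it Proof.} }
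\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{The Linearization Principle and Exact Decay Rates for Finite Energy Weak Solutions of the Compressible Navier-Stokes Equations in 3D Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the barotropic compressible Navier-Stokes equations in a three-dimensional bounded domain, with adiabatic exponent $\ga>3/2$, we prove the principle of linearized stability and instability in the class of Lions-Feireisl weak solutions. It holds at every smooth steady flow with positive density, however large, and perturbations are measured only by their relative energy. For potential forces with a positive equilibrium, including the unforced case, we show that every finite energy weak solution has an expansion of Foias-Saut type. The solution agrees with a smooth flow, determined by finitely many parameters, up to a relative energy $O(e^{-\om t})$ for every $\om$ below an explicit threshold. This identifies the exact decay rate whenever that rate is below the threshold. The threshold is a nonlinear effect of vacuum. It is optimal up to a factor of at most $7/4$, and exactly optimal for a class of potentials.
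\end{abstract}

Math Subject Classification: 35Q30; 76N10; 35B35; 35C20.

\section{Introduction}

Let $\Om\subset\R^3$ be a bounded connected domain with $C^\infty$ boundary. The density $\rho$ and the velocity $u$ of a viscous barotropic fluid in $\Om$ obey
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)+\na P(\rho)+Lu=\rho f,
\end{cases}
\end{equation}
where $Lu=-\mu\Delta u-(\mu+\lambda)\na\div u$, the force $f=f(x)$ is smooth on $\overline\Om$, and
\begin{equation}\label{par}
P(\rho)=A\rho^\ga,\qquad A>0,\quad\ga>\tfrac32,\qquad \mu>0,\quad 2\mu+3\lambda\ge0 .
\end{equation}
We prescribe
\begin{equation}\label{IB}
(\rho,\rho u)|_{t=0}=(\rho_0,m_0),\qquad u|_{\pa\Om}=u_b,
\end{equation}
where $u_b\in C^\infty(\overline\Om)$ is tangent to $\pa\Om$. The usual no-slip condition is $u_b=0$.

Stability for \eqref{NS} was first studied for smooth solutions. Matsumura-Nishida \cite{MN} treated states of rest, Valli \cite{V} small steady flows, and Matsumura-Padula \cite{MP} states of rest under large potential forces. For large data, global weak solutions were constructed by Lions \cite{L} and, for $\ga>3/2$, by Feireisl-Novotn\'y-Petzeltov\'a \cite{FNP}. See \cite{HPZ,LZ} for recent work on smaller $\ga$.

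The convergence of weak solutions to rest is due to Feireisl-Petzeltov\'a \cite{FP1}. Exponential rates were obtained under pointwise bounds on the density by Padula \cite{P} and Fang-Zi-Zhang \cite{FZZ}. Peng-Shi \cite{PS} removed these bounds when $f=0$, and their theorem was extended to large potential forces by Kang-Peng-Xiong \cite{KPX} and Song-Xiong \cite{SX}. In these results the limit is a state of rest. The rate comes from a Lyapunov functional, is not identified, and is allowed to depend on the initial energy.

For incompressible fluids much more is known. The stability of an arbitrary steady flow is decided by the spectrum of the linearized operator (Sattinger \cite{Sa}, Yudovich \cite{Y}). Under a potential force, every Leray solution decays at a rate given by a Stokes eigenvalue and has an asymptotic expansion (Foias-Saut \cite{FS1,FS2}). Both theories rest on parabolic smoothing, which the density in \eqref{NS} does not enjoy. The spectrum is known to be relevant for particular compressible flows, see for instance \cite{KN}. To our knowledge, however, there is no linearization principle for general steady compressible flows, and no exact rate or asymptotic profile is known for large weak solutions in bounded domains. This paper supplies both.

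We begin with the class of solutions. Put $H(\rho)=P(\rho)/(\ga-1)$ and
\[
a(v,\vp)=\int_\Om\big(\mu\na v:\na\vp+(\mu+\lambda)\div v\,\div\vp\big)dx .
\]

\begin{definition}[\cite{L,FNP}]\label{def}
We call $(\rho,u)$ a finite energy weak solution of \eqref{NS}--\eqref{IB} if the following hold for every $T>0$.

$\bullet$ $0\le\rho\in C([0,T];L^1)\cap L^\infty(0,T;L^\ga)$, $\rho u\in C_w([0,T];L^{2\ga/(\ga+1)})$, $u-u_b\in L^2(0,T;H^1_0)$, and the initial values are attained. Moreover $\rho\in L^{\ga+\theta_0}((0,T)\times\Om)$, with a fixed $\theta_0=\theta_0(\ga)>0$.

$\bullet$ The momentum equation holds in distributions. The continuity equation and its renormalizations
\[
b(\rho)_t+\div(b(\rho)u)+(\rho b'(\rho)-b(\rho))\div u=0,
\]
for $b\in C^1[0,\infty)$ constant near infinity, hold against test functions that are smooth up to $\pa\Om$.

$\bullet$ The energy $E(t)=\int_\Om(\frac12\rho|u-u_b|^2+H(\rho))dx$ belongs to $L^\infty(0,T)$ and satisfies
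\[
E'+a(u-u_b,u-u_b)\le\int_\Om\big[(\rho f-\rho u\cdot\na u_b-Lu_b)\cdot(u-u_b)-P(\rho)\div u_b\big]dx
\]
in $\mathcal D'(0,T)$. Its limit as $t\to0^+$ is at most the energy $E(0)$ of the data.
\end{definition}

\begin{remark}
For $u_b=0$ such solutions exist for all data of finite energy \cite{L,FNP,NS}. The passage to test functions up to the boundary is explained in \cite[Corollary 2.3]{PS}. For nonzero boundary velocities see \cite{CJN}. Our theorems concern all solutions in this class, and their proofs do not use existence.
\end{remark}

A \emph{steady flow} is a time-independent solution $(\rho_s,u_s)\in C^\infty(\overline\Om)$ with $\min\rho_s>0$. We fix one, write $P_s=P(\rho_s)$, and consider only solutions with $\int_\Om\rho\,dx=\int_\Om\rho_s\,dx$. For smooth $r>0$ and $U$, the relative energy is
\[
\E(\rho,u|r,U)=\int_\Om\Big(\frac12\rho|u-U|^2+G(\rho,r)\Big)dx,\qquad G(\rho,r)=H(\rho)-H(r)-H'(r)(\rho-r).
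\]
We set $\E_s(t)=\E(\rho,u|\rho_s,u_s)(t)$. Any relative energy differs from $E$ by a continuous function of time. For $t>0$ we always use its left-continuous representative. By weak lower semicontinuity, this representative dominates the above integral at every time.

The linearization of \eqref{NS} at $(\rho_s,u_s)$ is
\begin{equation}\label{lin}
\begin{cases}
q_t+\div(qu_s+\rho_sv)=0,\\
\rho_s(v_t+u_s\cdot\na v+v\cdot\na u_s)+\na(P'(\rho_s)q)+Lv=q(f-u_s\cdot\na u_s),\qquad v|_{\pa\Om}=0.
\end{cases}
\end{equation}
It defines a semigroup $S(t)$, with generator $\cA$, on
\[
\cH=\Big\{(q,v)\in L^2\times L^2:\int_\Om q\,dx=0\Big\},\qquad \|(q,v)\|^2=\int_\Om\big(H''(\rho_s)q^2+\rho_s|v|^2\big)dx .
\]
Three numbers govern the results:
\begin{equation}\label{om}
\sigma_0=-\sup_{z\in\operatorname{spec}\cA}\Re z,\qquad
\om^*=\frac{\min_{\overline\Om}P_s}{2\mu+\lambda},\qquad
\om_*=\min\Big\{\om^*,\ \frac{\min_{\pa\Om}P_s}{3\mu+\lambda}\Big\}.
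\end{equation}
By \eqref{par}, $\om_*\le\om^*\le\frac74\om_*$. Our first theorem is the linearization principle.

\begin{theorem}\label{Th1}
Let $(\rho_s,u_s)$ be any steady flow. For $\al>-\ga\om_*$, the spectrum of $\cA$ in $\{\Re z\ge\al\}$ consists of finitely many eigenvalues of finite multiplicity. Moreover:

$(i)$ If $\sigma_0>0$ and $0<\om<\min\{2\sigma_0,\om_*\}$, there are $\eps_0,C>0$ such that every finite energy weak solution with $\E_s(0)\le\eps_0^2$ satisfies
\[
\E_s(t)\le C\E_s(0)e^{-\om t}\qquad\text{for all }t\ge0 .
\]

$(ii)$ If $\sigma_0<0$, then for every smooth $X_0$ outside a proper closed subspace of $\cH$ there are $\delta,C>0$ with the following property. For all small $\eps>0$, every finite energy weak solution with initial density and velocity $(\rho_s,u_s)+\eps X_0$ satisfies $\E_s(t)>\delta$ at some time $t\le C|\log\eps|$.

$(iii)$ If a finite energy weak solution satisfies $\E_s(t)\to0$, then either
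\[
\limsup_{t\to\infty}\frac{\log\E_s(t)}t\le-\om_*,\qquad\text{or}\qquad\lim_{t\to\infty}\frac{\log\E_s(t)}t=2\Re z\quad\text{for an eigenvalue $z$ of }\cA .
\]

$(iv)$ If $0<2\sigma_0<\om_*$, then for every smooth $X_0$ outside a proper closed subspace and all small $\eps>0$, this limit equals $-2\sigma_0$ for every solution starting from $(\rho_s,u_s)+\eps X_0$.
\end{theorem}

Next we turn to the setting of \cite{PS,KPX,SX}, namely
\begin{equation}\label{static}
u_b=u_s=0,\qquad f=\na F,\qquad H'(\rho_s)=F+\text{const},\qquad\min\rho_s>0 .
\end{equation}
When $F=0$, $\rho_s$ is the mean density. We use the following known result.

\begin{lemma}[\cite{PS} for $F=0$; \cite{KPX,SX}; see also \cite{FP1}]\label{known}
Under \eqref{static}, every finite energy weak solution with the mass of $\rho_s$ satisfies $\E_s(t)\to0$ as $t\to\infty$.
\end{lemma}

Under \eqref{static} we shall see that $\sigma_0>0$. Let $\Lambda$ be the finite set of eigenvalues of $\cA$ with $\Re z>-\om_*/2$. Let $\cH_\Lambda$ be the real finite-dimensional space spanned by the corresponding generalized eigenfunctions. Let $\Lambda^\#$ be the finite set of all sums $z=z_1+\dots+z_m$, with $m\ge1$ and $z_i\in\Lambda$, for which $\Re z>-\om_*/2$. In Section 4, by solving finitely many linear stationary problems, we attach to each $\xi\in\cH_\Lambda$ a flow
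\begin{equation}\label{flow}
(r_\xi,U_\xi)=(\rho_s,0)+\sum_{z\in\Lambda^\#}e^{zt}Y_z(t,x).
\end{equation}
Each $Y_z$ is a polynomial in $t$ with coefficients in $C^\infty(\overline\Om)$, and the part of the sum that is linear in $\xi$ is $S(t)\xi$. The next theorem requires no smallness.

\begin{theorem}\label{Th2}
Assume \eqref{static}. For every finite energy weak solution there is a unique $\xi\in\cH_\Lambda$ such that
\begin{equation}\label{exp}
\E(\rho,u|r_\xi,U_\xi)(t)=O(e^{-\om t})\quad\text{as }t\to\infty,\qquad\text{for every }\om<\om_* .
\end{equation}
If $\xi=0$, this says that $\E_s(t)=O(e^{-\om t})$. If $\xi\ne0$, then for some $z\in\Lambda$ and some integer $k\ge0$,
\begin{equation}\label{equiv}
\E_s(t)=\big(\tfrac12+o(1)\big)\|S(t)\xi\|^2\asymp t^{2k}e^{2t\Re z}.
\end{equation}
Furthermore, for each $\om<\om_*$ there are $\eps_0,C>0$ such that $\E_s(0)\le\eps_0^2$ implies
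\begin{equation}\label{unif}
\|\xi\|^2\le C\E_s(0),\qquad\E(\rho,u|r_\xi,U_\xi)(t)\le C\E_s(0)e^{-\om t}\quad\text{for all }t\ge0 .
\end{equation}
\end{theorem}

The last theorem shows that a threshold must be present.

\begin{theorem}\label{Th3}
Assume \eqref{static} and let $\om>\om^*$. There are $c,C>0$ and smooth initial data, with $\eps^2:=\E_s(0)>0$ arbitrarily small, for which every finite energy weak solution satisfies
\begin{equation}\label{vac1}
|\{x\in\Om:\rho(t,x)=0\}|\ge c\eps^2e^{-\om t}-C\eps^{8/3}\qquad\text{for a.e. }t>0.
\end{equation}
If in addition $\om<\frac43\om_*$, then
\begin{equation}\label{vac2}
|\{x\in\Om:\rho(t,x)=0\}|\ge c\eps^2e^{-\om t}\qquad\text{for a.e. }t>0.
\end{equation}
\end{theorem}

\begin{remark}
Since $G(0,r)=P(r)$, the volume of the vacuum bounds the relative energy from below, for any reference flow with density bounded away from zero. Hence \eqref{vac1} shows that Theorem \ref{Th1}$(i)$ and \eqref{unif} are false for exponents above $\om^*$. If $\om^*<\frac43\om_*$, then \eqref{exp} fails above $\om^*$ even for individual solutions. When $F=0$ this condition means $\lambda>\mu$.

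The threshold $\om_*$ is therefore exact whenever $(2\mu+\lambda)\min_{\pa\Om}P_s\ge(3\mu+\lambda)\min_{\overline\Om}P_s$. When $F=0$, we locate the optimal threshold only between $P_s/(3\mu+\lambda)$ and $P_s/(2\mu+\lambda)$. We do not treat the endpoint $\om=\om_*$, nor stability in the neutral case $\sigma_0=0$.
\end{remark}

\begin{remark}
By Theorem \ref{Th2}, every weak solution decays at each rate $\om<\min\{2\sigma_0,\om_*\}$, whatever its initial energy. The Appendix shows that either term of this minimum can be the smaller one when $F=0$. At low Mach number, the exact rate is the linear one, $2\sigma_0$, and the expansion has arbitrarily many terms. For large $\lambda$, vacuum is decisive, and the linearized system overestimates the rate by a factor of at least $2\ga-o(1)$.
\end{remark}

We now describe the proofs. A solution of relative energy $\eps^2$ is not a small perturbation in any pointwise sense, since its density may vanish or be large on a set of measure about $\eps^2$. After division by $\eps$, such solutions converge weakly to a solution of \eqref{lin}, but part of the energy can be lost in the limit. The central estimate (Lemma \ref{defect}) says that this part decays like $e^{-\om_*t}$, however large the steady flow is.

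Three observations give this estimate. First, if $r$ is the reference density and $y=\rho/r$, the functionals $\int rb(y)dx$ evolve without any contribution from $\div u_s$. This is not true of the relative energy itself. Second, testing the momentum equation with $L^{-1}\na(rb(y))$ expresses their derivatives through a single operator, whose essential spectrum is $\{(2\mu+\lambda)^{-1},(3\mu+\lambda)^{-1}\}$. Third, $(P(\rho)-P(r))^2\ge P(r)G(\rho,r)$, with equality at $\rho=0$. Thus vacuum is the slowest state to relax.

Several ingredients have earlier sources. The relative energy inequality is from \cite{FJN}, and Bogovskii test functions of the density are used as in \cite{L,PS}. The damping of the density by the effective viscous flux goes back to Hoff \cite{H} and Lions \cite{L}, and was applied to oscillation defects in \cite{FP2}. The operator just mentioned belongs to the theory of the Cosserat spectrum, see Mikhlin \cite{Mi} and, for the linearization at rest, Levitin \cite{Lev}. Our proof of Lemma \ref{cos}$(i)$ follows an idea of Crouzeix \cite{Cr}. Inequality \eqref{LY} is a nonlinear version of a standard criterion for quasi-compactness \cite{He}. The competition between eigenvalues and a high-frequency rate has an analogue in Lebeau's work on damped waves \cite{Le}.

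Section 2 contains the preliminary lemmas. Theorems \ref{Th1}, \ref{Th2} and \ref{Th3} are proved in Sections 3, 4 and 5. We write $\|\cdot\|_p$ for the norm of $L^p(\Om)$, and $\nu=2\mu+\lambda$, $\nu'=3\mu+\lambda$. Constants may depend on $\Om$, the coefficients, the steady flow and the chosen exponents, but never on the weak solution.

\section{Preliminaries}

A \emph{comparison flow} is a pair $(r,U)$, smooth in $(t,x)$ up to the boundary, such that $U=u_b$ on $\pa\Om$, $\int r\,dx=\int\rho_s\,dx$, and
\[
\eta(t):=\|(r-\rho_s,U-u_s)(t)\|_{C^2(\overline\Om)}\le\tfrac12\min\rho_s .
\]
With $J=\na H'(r)+r^{-1}LU$, its residuals are
\[
R_1=r_t+\div(rU),\qquad R_2=U_t+U\cdot\na U+J-f,\qquad R(t)=\|R_1\|_\infty+\|R_2\|_\infty .
\]
Given also a weak solution, we write
\[
w=u-U,\qquad y=\rho/r,\qquad D=\|\na w\|_2,\qquad\E=\E(\rho,u|r,U),\qquad\rho''=\rho1_{\{y>2\}} .
\]
We have $G(\rho,r)=P(r)g(y)$, where
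\begin{equation}\label{g}
g(y)=y\int_1^y\frac{\tau^\ga-1}{\tau^2}d\tau\le(y^\ga-1)(y-1)\le(y^\ga-1)^2 .
\end{equation}
The function $g$ is comparable to $(y-1)^2$ on $[0,2]$ and to $y^\ga$ on $[2,\infty)$. Hence, for $1\le p\le\ga$,
\begin{equation}\label{coer}
\|(\rho-r)1_{\{y\le2\}}\|_2^2+\|\rho''\|_p^p+\|\rho-r\|_{6/5}^2+|\{\rho=0\}|\le C\E .
\end{equation}
For the third term we used $\|\rho''\|_{6/5}^{6/5}\le\|\rho\|_1^{2/5}\|\rho''\|_{4/3}^{4/5}$. We shall need two versions of the perturbation,
\[
X=\big(\rho-r,\ \rho w/\rho_s\big),\qquad Z=\big(2r(\sqrt y-1),\ \sqrt{\rho/\rho_s}\,w\big).
\]
The first is weakly continuous in time and the second is square integrable. Since $(\sqrt y-1)^2\le Cg(y)$,
\begin{equation}\label{XZ}
\|Z\|^2\le C\E,\qquad\|Z-X\|_1\le C\sqrt\E(\sqrt\E+\eta).
\end{equation}

\begin{lemma}\label{basic}
The following equations hold, the first and the third up to the boundary:
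\begin{align}
&(\rho-r)_t+\div((\rho-r)U+\rho w)=-R_1,\label{e1}\\
&(\rho w)_t+\div(\rho u\otimes w)+\na(P(\rho)-P(r))+Lw=-\rho w\cdot\na U+(\rho-r)J-\rho R_2,\label{e2}\\
&(rb(y))_t+\div(rb(y)u)=(b(y)-yb'(y))(\div(rw)+R_1).\label{e3}
\end{align}
Here $b$ may be any $C^1$ function with $|b|+|yb'|\le C(1+y)^{\ga/2}$, plus a linear function. One may also take $b=1_{\{0\}}$, with $yb'=0$. Moreover, for all $0\le t_1\le t_2$,
\begin{equation}\label{gron}
\E(t_2)+\int_{t_1}^{t_2}D^2dt\le Ce^{C(t_2-t_1)}\Big(\E(t_1)+\sup_{[t_1,t_2]}R^2\Big).
\end{equation}
\end{lemma}

\pf Equations \eqref{e1} and \eqref{e2} follow by subtraction. If $b$ is constant near infinity, approximate $rb(\rho/r)$ in $C^1$ by finite sums of products $b_i(\rho)\phi_i(r)$ and use the renormalized equation. This gives \eqref{e3}. For linear $b$, \eqref{e3} is the continuity equation. The other cases follow by dominated convergence, with $b(y)=\chi(my)$, $m\to\infty$, for the last one. Here $\chi$ is a cut-off with $\chi(0)=1$.

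Combine the energy inequality with the momentum equation tested by $U-u_b$ and the continuity equation tested by $\frac12|U|^2-\frac12|u_b|^2-H'(r)$. As in \cite{FJN}, this gives
\begin{equation}\label{REI}
\begin{aligned}
\E'+a(w,w)\le\int_\Om\big[&-\rho(w\cdot\na U)\cdot w-(\ga-1)G(\rho,r)\div U+(y-1)w\cdot LU\\
&-\rho w\cdot R_2-H''(r)(\rho-r)R_1\big]dx .
\end{aligned}
\end{equation}
By \eqref{coer}, the right side is at most $\frac\mu2D^2+C\E+CR^2$. Gronwall's lemma gives \eqref{gron}. \qed

Next we introduce the operators used to build test functions. Let $\cT_0h\in H^1_0$ solve
\[
a(\cT_0h,\vp)=\int_\Om h\div\vp\,dx\quad\text{for all }\vp\in H_0^1,\qquad\text{and put}\quad\cC h=\div\cT_0h .
\]
Let $\cT_1h=\mathcal B(h-\overline h)$, where $\overline h$ is the mean of $h$ and $\mathcal B$ is the Bogovskii operator \cite{B,GA,NS}. Recall that $\mathcal B$ is a right inverse of the divergence, that it maps mean-free $L^p$ functions boundedly into $W_0^{1,p}$, and that $\|\mathcal B\div\Phi\|_p\le C\|\Phi\|_p$ for $\Phi\in C_c^\infty(\Om)$. Also $\cT_0^*=\div L^{-1}$, where $L$ carries the Dirichlet condition. By these facts and the $L^p$ theory of the Lam\'e system, both $\cT=\cT_0$ and $\cT=\cT_1$ satisfy
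\begin{equation}\label{T}
\cT:L^p\to W_0^{1,p},\qquad\cT^*:L^p\to W^{1,p},\qquad1<p<\infty .
\end{equation}
In particular $\cT':=(\na\cT^*)^*$ is bounded on every such $L^p$. Let $\cQ$ be the orthogonal projection of $L^2(\Om)$ onto the harmonic functions.

\begin{lemma}\label{cos}
$(i)$ For $\chi\in C^\infty(\overline\Om)$ and every integer $k\ge0$, the operators $\cC-\nu^{-1}(I-\cQ)-\nu'^{-1}\cQ$ and $[\cQ,\chi]$ are bounded from $H^k$ to $H^{k+1}$.

$(ii)$ If $h_n\wto0$ in $L^2$, then
\[
\liminf_{n\to\infty}\int_\Om\big(P_sh_n\,\cC(\rho_sh_n)-\om_*\rho_sh_n^2\big)dx\ge0 .
\]

$(iii)$ If $h$ is supported in a fixed ball $B\Subset\Om$, then $\|\cC h-h/\nu\|_\infty\le C\|h\|_1$.
\end{lemma}

\pf $(i)$ We have $h=\Delta\phi+\cQ h$, where $\phi\in H_0^2$ solves $\Delta^2\phi=\Delta h$. So $\cQ$ is bounded on each $H^k$, and it suffices to consider smooth $h$. Since $\cT_0\Delta\phi=\na\phi/\nu$, we have $\cC=\nu^{-1}$ on the range of $I-\cQ$.

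Now let $h$ be harmonic, $\vp=\cT_0h$ and $\pi=h-(\mu+\lambda)\div\vp$. Then $\mu\Delta\vp=\na\pi$, and both $\div\vp$ and $\pi$ are harmonic. Take $d\in C^\infty(\overline\Om)$ with $d=0$ and $\na d=n$ on $\pa\Om$. The function $\psi=2\mu\na d\cdot\vp-d\pi$ vanishes on $\pa\Om$ and satisfies
\[
\Delta\psi=2\mu\na\Delta d\cdot\vp+4\mu\na^2d:\na\vp-\pi\Delta d .
\]
Hence $\|\psi\|_{H^{k+2}}\le C\|h\|_{H^k}$. On the boundary, $\pa_n\psi=2\mu\div\vp-\pi=\nu'\cC h-h$. As $\nu'\cC h-h$ is harmonic, its $H^{k+1}$ norm is at most $C\|h\|_{H^k}$. This proves the first assertion.

For the second, write $[\cQ,\chi]=\cQ\chi(I-\cQ)-(I-\cQ)\chi\cQ$. The first term gains a derivative because $\cQ(\chi\Delta\phi)=-\cQ(2\na\chi\cdot\na\phi+\phi\Delta\chi)$. The second does so because $\Delta(\chi\cQ h)$ involves only one derivative of $\cQ h$.

$(ii)$ Put $\tilde h_n=\sqrt{\rho_sP_s}\,h_n$. By $(i)$ and Rellich's theorem,
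\[
\int_\Om P_sh_n\cC(\rho_sh_n)dx=\frac1\nu\|\tilde h_n\|_2^2-\Big(\frac1\nu-\frac1{\nu'}\Big)\|\cQ\tilde h_n\|_2^2+o(1).
\]
Let $0\le\chi\le1$ be smooth and equal to one near $\pa\Om$. Interior estimates for harmonic functions show that $(1-\chi)\cQ$ is compact, and so is its adjoint. Thus $\|\cQ\tilde h_n\|_2\le\|\chi\tilde h_n\|_2+o(1)$. The integral is therefore at least
\[
\int_\Om\Big(\frac{1-\chi^2}\nu+\frac{\chi^2}{\nu'}\Big)P_s\rho_sh_n^2dx-o(1).
\]
Shrinking the support of $\chi$ to $\pa\Om$ gives $(ii)$.

$(iii)$ Let $\chi\in C_c^\infty(\Om)$ equal one near $\overline B$, and let $\vp_1=\nu^{-1}\chi\na\Delta_{\R^3}^{-1}h$. The functions $L\vp_1+\na h$ and $\div\vp_1-h/\nu$ are smooth, with all $C^k$ norms bounded by $C_k\|h\|_1$. Apply elliptic regularity to $\cT_0h-\vp_1$. \qed

We fix the exponents
\[
\tg=\min\{\ga,2\},\quad\frac1{p_0}=\frac23-\frac1\tg,\quad\frac1{p_1}=\frac1{p_0}+\frac16,\quad\frac1{p_2}=\frac1{p_0}+\frac12,\quad\theta=\min\Big\{\theta_0,\frac\ga{p_0}\Big\}.
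\]
Thus $6\le p_0<\infty$, $3\le p_1<6$, $\frac32\le p_2<2$ and $W^{1,p_2}\subset L^{p_1}$.

\begin{lemma}\label{test}
Assume $\E\le1$ and $R\le1$ on $[0,T]$. Let $h\in L^\infty(0,T;L^{p_0})\cap L^{1+\ga/\theta}((0,T)\times\Om)$ satisfy
\[
h_t+\div(hu)=\Sigma\in L^2(0,T;L^{p_2})
\]
up to the boundary. Let $\vp=\cT h$, with $\cT=\cT_0$ or $\cT_1$. Then in $\mathcal D'(0,T)$
\begin{equation}\label{flux}
a(w,\vp)-\int_\Om(P(\rho)-P(r))\div\vp\,dx=-I_0'+I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{align*}
|I_0|&\le C\E^{1/2}\big(\|\vp\|_2+\E^{1/3}\|h\|_2\big),\\
|I_1|&\le CD^2\big(\|h\|_{3/2}+\E^{1/\tg}\|h\|_{p_0}\big),\\
|I_2|&\le C\min\{\|w\|_2\|h\|_2,\ D\|h\|_{6/5}\}+CD\E^{1/\tg}\|h\|_{p_1},\\
|I_3|&\le C\|w\|_2\|\Sigma\|_{6/5}+CD\E^{1/\tg}\|\Sigma\|_{p_2},\\
|I_4|&\le C(\E^{1/2}+R)\|\vp\|_2+C\E^{2/3}\|h\|_{3/2}.
\end{align*}
\end{lemma}

\pf Testing the equation for $h$ by $\cT^*\Phi$ shows that $\vp_t=\cT'(hu)+\cT\Sigma\in L^2(0,T;L^{p_1})$. Moreover $\na\vp$ has the integrability of $h$. On the other hand,
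\[
\rho w\in L^2(0,T;L^{p_1'}),\qquad\rho u\otimes w\in L^1(0,T;L^{p_0'}),\qquad P(\rho)\in L^{1+\theta/\ga}((0,T)\times\Om).
\]
By mollification in time and density, $\psi(t)\vp$ is an admissible test function in \eqref{e2} for $\psi\in C_c^\infty(0,T)$. This gives \eqref{flux} with
\begin{gather*}
I_0=\int\rho w\cdot\vp\,dx,\qquad I_1=\int\rho w\cdot\big(w\cdot\na\vp+\cT'(hw)\big)dx,\\
I_2=\int\big[\rho w\cdot(U\cdot\na\vp+\cT'(hU))-\rho(w\cdot\na U)\cdot\vp\big]dx,\\
I_3=\int\rho w\cdot\cT\Sigma\,dx,\qquad I_4=\int\big((\rho-r)J-\rho R_2\big)\cdot\vp\,dx .
\end{gather*}
Split each integral into the parts $\{y\le2\}$ and $\{y>2\}$. On the first set $\rho$ is bounded, and H\"older's inequality, \eqref{T} and $\|w\|_6\le CD$ give the first term of each estimate. On the second set use $\|\rho''w\|_{p_1'}\le C\E^{1/\tg}D$ for $I_1,I_2,I_3$. For $I_0$ and $I_4$ use $\|\rho''\|_{3/2}\le C\E^{2/3}$, $\|\vp\|_6\le C\|h\|_2$ and $\|\vp\|_3\le C\|h\|_{3/2}$. \qed

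Finally we treat the linearized system.

\begin{lemma}\label{semi}
For every initial value in $\cH$, \eqref{lin} has a unique weak solution with $(q,v)\in L^\infty(0,T;\cH)$ and $v\in L^2(0,T;H^1_0)$. These solutions form a $C_0$ semigroup. For $\al>-\ga\om_*$, the spectrum of $\cA$ in $\{\Re z\ge\al\}$ is a finite set of eigenvalues of finite algebraic multiplicity. If none of them has real part $\al$, and $\Pi$ is their spectral projection, then $\|S(t)(I-\Pi)\|\le Ce^{\al t}$.
\end{lemma}

\pf For given $v$, the first equation is uniquely solved along the flow of $u_s$, which preserves $\overline\Om$. For given $q$, the second is a linear parabolic system. A contraction argument on short intervals gives existence, uniqueness and continuity in time.

Let $(q_n,v_n)$ be solutions whose initial values lie in the unit ball and tend weakly to zero. Then $(q_n,v_n)(t)\wto0$ for each $t$. By compactness, $v_n$ and $\cT_0q_n$ tend to zero in $L^2((0,T)\times\Om)$, while $\pa_t\cT_0q_n=\cT_0'(q_nu_s+\rho_sv_n)$ is bounded there. Test the second equation by $\psi(t)\cT_0q_n$, where $0\le\psi\in C_c^\infty(0,T)$. By Lemma \ref{cos}$(ii)$ and Fatou's lemma,
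\[
\iint\psi q_n\div v_n=\iint\psi P'(\rho_s)q_n\cC q_n+o(1)\ge\ga\om_*\iint\psi\frac{q_n^2}{\rho_s}-o(1).
\]
Since $\div(\rho_su_s)=0$, the first equation gives
\[
\frac12\frac d{dt}\int\frac{q_n^2}{\rho_s}dx=-\int\frac{q_n}{\rho_s}\div(\rho_sv_n)dx .
\]
So every weak-$*$ limit $e(t)$ of $\int q_n^2/\rho_s\,dx$ satisfies $e'+2\ga\om_*e\le0$. Bounding the norm at time $T$ by its mean over $(T-1,T)$, we get
\[
\limsup_n\|(q_n,v_n)(T)\|\le Ce^{-\ga\om_*T},
\]
with $C$ independent of $T\ge1$. In a Hilbert space this bounds the essential norm of $S(T)$. Hence the essential growth bound of the semigroup is at most $-\ga\om_*$. The remaining assertions are the spectral decomposition above the essential growth bound \cite[Theorem V.3.1]{EN}. \qed

We extend each spectral projection to $L^2\times L^2$ by composing it with the orthogonal projection onto $\cH$.

\section{Proof of Theorem \ref{Th1}}

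In this section, weak solutions may be translated in time. A sequence of weak solutions and comparison flows on $[0,T]$ is called \emph{infinitesimal}, with scale $\eps_n\to0$ and profile $X_0$, if
\[
\sup_{[0,T]}\eta_n\to0,\qquad\sup_{[0,T]}R_n=o(\eps_n),\qquad\E_n(0)\le\eps_n^2,\qquad Z_n(0)/\eps_n\wto X_0\ \text{ in }L^2 .
\]
By \eqref{XZ}, $X_0\in\cH$ and $\|X_0\|\le C$. By \eqref{gron},
\begin{equation}\label{bd}
\sup_{[0,T]}\E_n+\int_0^TD_n^2dt\le C_T\eps_n^2 .
\end{equation}

\begin{lemma}\label{weak}
For an infinitesimal sequence, $Z_n(t)/\eps_n\wto S(t)X_0$ in $L^2$ for every $t\in[0,T]$.
\end{lemma}

\pf Divide \eqref{e1} and \eqref{e2} by $\eps_n$. By \eqref{bd}, the pairings of $X_n/\eps_n$ with test functions are equicontinuous in time. By \eqref{XZ}, a subsequence of $Z_n(t)/\eps_n$ then converges weakly, for every $t$, to some $(q,v)(t)$. This is also the limit of $X_n(t)/\eps_n$ in distributions. Since $\rho_n\to\rho_s$ in $L^\infty(0,T;L^{3/2})$, we have $w_n/\eps_n\wto v$ in $L^2(0,T;H^1_0)$. The terms $\rho_nw_n\otimes w_n$ and
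\[
P(\rho_n)-P(r_n)-P'(r_n)(\rho_n-r_n)=(\ga-1)G(\rho_n,r_n)
\]
are $O(\eps_n^2)$ in $L^1$. Hence $(q,v)$ solves \eqref{lin} with initial value $X_0$, and uniqueness completes the proof. \qed

The following estimate is the main step. Its proof is given at the end of the section.

\begin{lemma}\label{defect}
There is $C_0$ such that, for every $T\ge1$ and every infinitesimal sequence on $[0,T]$ with profile $X_0=0$,
\[
\limsup_{n\to\infty}\E_n(T)/\eps_n^2\le C_0e^{-\om_*T}.
\]
\end{lemma}

We first derive two inequalities attached to a gap in the spectrum.

\begin{lemma}\label{gap}
Let $-\om_*/2<\al_-\le\al_+$, and suppose that no eigenvalue has real part in $[\al_-,\al_+]$. Let $\Pi$ be the spectral projection for $\{\Re z>\al_+\}$. There are $T,C_1,K>0$ and, for each $\kappa>0$, a number $\delta>0$ with the following property. If $\E(0)\le\delta$ and $\eta,R\le\delta$ on $[0,T]$, then
\begin{equation}\label{A}
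\E(T)\le\tfrac12e^{2\al_-T}\E(0)+C_1\|\Pi Z(T)\|^2+K\sup_{[0,T]}R^2 .
\end{equation}
If moreover $R=0$, then
\begin{equation}\label{B}
\|\Pi Z(T)\|\ge2e^{\al_+T}\|\Pi Z(0)\|-\kappa\sqrt{\E(0)} .
\end{equation}
\end{lemma}

\pf Choose $-\om_*/2<\al'<\al<\al_-$ so that $[\al,\al_+]$ still contains no real part of an eigenvalue. Choose $T_0\ge1$ with $C_0e^{-\om_*T_0}<e^{2\al'T_0}$. We claim that, for some $K_0$ and for sufficiently small $\E(0)$, $\eta$ and $R$,
\begin{equation}\label{LY}
\E(T_0)\le e^{2\al'T_0}\E(0)+K_0\Big(\|Z(0)\|_{H^{-1}}^2+\sup_{[0,T_0]}R^2\Big).
\end{equation}
Otherwise there are counterexamples with $K_0=n$ and $\E_n(0),\eta_n,R_n\le1/n$. Put $\eps_n^2=\E_n(0)+\sup R_n^2$. By \eqref{gron}, $\eps_n>0$ and $\|Z_n(0)\|_{H^{-1}}^2+\sup R_n^2\le C\eps_n^2/n$. So the sequence is infinitesimal with profile zero, and $\E_n(0)/\eps_n^2\to1$. This contradicts Lemma \ref{defect}.

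Now take any infinitesimal sequence on $[0,T]$, where $T=mT_0$. Iterating \eqref{LY}, and using Lemma \ref{weak} and the compact embedding $L^2\subset H^{-1}$, we get
\[
\limsup_n\frac{\E_n(T)}{\eps_n^2}\le e^{2\al'T}+C\sum_{j=0}^{m-1}e^{2\al'(T-jT_0)}\|S(jT_0)X_0\|^2 .
\]
By Lemma \ref{semi}, for $0\le t\le T$,
\[
\|S(t)X_0\|\le Ce^{\al t}+Ce^{-\al_+(T-t)}\|\Pi S(T)X_0\| .
\]
Summing the geometric series, we find $C_1$, independent of $m$, such that
\begin{equation}\label{lim}
\limsup_n\E_n(T)/\eps_n^2\le C_1e^{2\al T}+C_1\|\Pi S(T)X_0\|^2 .
\end{equation}
Fix $m$ so large that $C_1e^{2\al T}<\frac12e^{2\al_-T}$ and $\|S(T)\xi\|\ge2e^{\al_+T}\|\xi\|$ for all $\xi$ in the range of $\Pi$.

If \eqref{A} failed with $K=n$ and $\delta=1/n$ for every $n$, the same normalization would give an infinitesimal subsequence with $\E_n(0)/\eps_n^2\to1$. As $\Pi$ has finite rank, $\Pi Z_n(T)/\eps_n\to\Pi S(T)X_0$ strongly. This contradicts \eqref{lim}. In the same way, counterexamples to \eqref{B} with $\delta=1/n$ would give $\|S(T)\Pi X_0\|\le2e^{\al_+T}\|\Pi X_0\|-\kappa$, which is impossible. \qed

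We can now prove Theorem \ref{Th1}. The assertion on the spectrum is contained in Lemma \ref{semi}. We take $(r,U)=(\rho_s,u_s)$, so that $\eta=R=0$.

For $(i)$, apply Lemma \ref{gap} with $\al_\pm=-\om/2$. Then $\Pi=0$, and $\E_s((j+1)T)\le e^{-\om T}\E_s(jT)$ for all $j$ by induction. Intermediate times are covered by \eqref{gron}.

For the other parts, let $[\al_-,\al_+]$ be as in Lemma \ref{gap}. Take $M^2\ge2C_1$ and $\kappa=e^{\al_+T}/M$, and write $e_j=\E_s(jT)$ and $\ell_j=\|\Pi Z(jT)\|$. As long as $e_j\le\delta$, inequalities \eqref{A} and \eqref{B} give
\begin{align}
e_j\le M^2\ell_j^2\quad&\Longrightarrow\quad\ell_{j+1}\ge e^{\al_+T}\ell_j\ \text{ and }\ e_{j+1}\le M^2\ell_{j+1}^2,\label{c1}\\
e_{j+1}>M^2\ell_{j+1}^2\quad&\Longrightarrow\quad e_{j+1}\le e^{2\al_-T}e_j.\label{c2}
\end{align}

For $(ii)$, choose the gap inside $(0,-\sigma_0)$, so that $\Pi\ne0$. If $X_0$ is smooth and $\Pi X_0\ne0$, we can fix $M$, independent of small $\eps$, such that $e_0\le M^2\ell_0^2$. Also $\ell_0\ge c\eps$. By \eqref{c1} and \eqref{XZ}, $e_j\ge c\eps^2e^{2\al_+jT}$ until $e_j$ exceeds $\delta$. This proves $(ii)$.

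For $(iii)$, we may assume that $\E_s$ never vanishes, since otherwise it stays zero by \eqref{gron}. Let $\underline\ell$ and $\overline\ell$ be the lower and upper limits of $(2t)^{-1}\log\E_s(t)$. For large $j$ we have $e_j\le\delta$. If $e_j\le M^2\ell_j^2$ for one such $j$, then \eqref{c1}, \eqref{XZ} and \eqref{gron} give $\underline\ell\ge\al_+$. Otherwise \eqref{c2} gives $\overline\ell\le\al_-$. This alternative holds for every gap, and the real parts of the eigenvalues are discrete above $-\om_*/2$. Hence, if $\overline\ell>-\om_*/2$, then $\underline\ell=\overline\ell$ and this number is the real part of an eigenvalue.

For $(iv)$, choose the gap just below $-\sigma_0$, so that $\Pi$ involves only eigenvalues of real part $-\sigma_0$. Let $\Pi X_0\ne0$. For small $\eps$, part $(i)$ gives $e_j\le\delta$ for all $j$. Then \eqref{c1} gives $\underline\ell\ge\al_+$, and $(iii)$ forces $\underline\ell=\overline\ell=-\sigma_0$.

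\medskip
It remains to prove Lemma \ref{defect}. We drop the index $n$ and pass to subsequences freely. Constants may depend on $T$ until the last step.

\medskip
\noindent{\it Step 1. The velocity and the test functions.}
By Lemma \ref{weak}, $X(t)/\eps\to0$ in distributions for every $t$. Moreover $\rho w/\eps$ is bounded in $L^\infty(0,T;L^{2\ga/(\ga+1)})$, and $2\ga/(\ga+1)>6/5$. So $\rho w/\eps\to0$ in $L^2(0,T;H^{-1})$. Pair it with $w$, and use $\|w\|_2^2\le C\int\rho|w|^2dx+C\|\rho-r\|_{3/2}D^2$. We obtain
\begin{equation}\label{w0}
\int_0^T\!\!\int_\Om(1+\rho)|w|^2dxdt=o(\eps^2).
\end{equation}

Let $b\in C^1[0,\infty)$ be smooth near $1$, with $b(1)=0$ and $|b|+|yb'|\le C(1+y)^\theta$. Put $h=rb(y)$. Then
\[
|b(y)-b'(1)(y-1)|+|b(y)|^p\le Cg(y)\qquad\text{for }2\le p\le p_0 .
\]
Hence $\|h\|_p\le C\eps^{2/p}$ for these $p$, and $|\overline h|\le C\eps^2$. Also $h(t)/\eps\wto0$ in $L^2$ for each $t$, so that $\|\cT h(t)\|_2=o(\eps)$. By \eqref{e3}, $\|\Sigma\|_{p_2}\le C(D+R)$. With \eqref{bd} and \eqref{w0}, each $I_j$ in Lemma \ref{test} is therefore $o(\eps^2)$ in $L^1(0,T)$. Thus, for $\psi\in C_c^\infty(0,T)$,
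\begin{equation}\label{fl}
\int_0^T\psi\,a(w,\cT h)dt=\iint\psi P(r)(y^\ga-1)\div\cT h\,dxdt+o(\eps^2).
\end{equation}

\noindent{\it Step 2. Large densities.}
Let $\Theta$ be smooth, concave and nondecreasing, with $\Theta(\tau)=\tau$ for $\tau\le1$ and $\Theta$ constant for $\tau\ge3$. For integers $k\ge2^\ga$ put
\[
b_k(y)=k\Theta\Big(\frac{y^\ga-1}k\Big).
\]
These functions have the sign of $y-1$, and $|b_k|$ increases to $|y^\ga-1|$ with $k$.

Fix an interval $I\Subset(0,T)$, and take $0\le\psi\le1$ with $\psi=1$ on $I$. Use \eqref{fl} with $\cT=\cT_1$, for which $\div\cT h=h-\overline h$. The mean $\overline h$ contributes $O(\eps^3)$. So for $b=b_k$, and also for $b=(1+y)^\theta-2^\theta$,
\[
\iint\psi(y^\ga-1)b(y)\le C\eps\Big(\iint\psi\,b(y)^2\Big)^{1/2}+o(\eps^2),
\]
with $C$ independent of $b$. The second choice gives
\begin{equation}\label{tail}
\int_I\int_{\{y\ge2\}}y^{\ga+\theta}dxdt\le C\eps^2 .
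\end{equation}
For the first choice we use $b_k^2\le(y^\ga-1)b_k$. It follows that the limits
\[
N_k=\lim_{n\to\infty}\eps^{-2}\int_I\int_\Om b_k(y)^2dxdt,
\]
which exist along a diagonal subsequence, are bounded uniformly in $k$. They increase to some $N_\infty<\infty$.

\medskip
\noindent{\it Step 3. The damping.}
Now let $0\le\psi\in C_c^\infty(I)$ and $h_k=rb_k(y)$. With $\cT=\cT_0$, \eqref{fl} becomes
\begin{equation}\label{fl0}
\iint\psi h_k\div w=\iint\psi P(r)(y^\ga-1)\,\cC h_k+o(\eps^2).
\end{equation}
For $m>k$, split $y^\ga-1=b_k+(b_m-b_k)+(y^\ga-1-b_m)$.

The last part lies between $0$ and $y^\ga1_{\{y^\ga>m\}}$. Let $p'=1+\theta/(2\ga)$, and let $p$ be the conjugate exponent. By \eqref{tail}, the $p'$-th power of this part has integral at most $Cm^{-\theta/(2\ga)}\eps^2$ over $I\times\Om$. Also $\|\cC h_k\|_p^p\le C_k\eps^2$. So its contribution to \eqref{fl0} is at most $C_km^{-c}\eps^2$, with $c>0$.

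For the middle part, $(b_m-b_k)^2\le b_m^2-b_k^2$. Its contribution is therefore at most
\[
C\big((N_\infty-N_k)^{1/2}N_\infty^{1/2}+o(1)\big)\eps^2,
\]
with $C$ independent of $k$ and $m$.

In the first part we replace $r$ by $\rho_s$, at a cost $o(\eps^2)$. We then apply Lemma \ref{cos}$(ii)$ to $b_k(y)/\eps$ at each time, and Fatou's lemma in $t$. Letting $n\to\infty$ and then $m\to\infty$, we obtain
\begin{equation}\label{damp}
\liminf_{n\to\infty}\eps^{-2}\iint\psi\big(h_k\div w-\om_*rb_k(y)^2\big)\ge-C(N_\infty-N_k)^{1/2}.
\end{equation}

\noindent{\it Step 4. Conclusion.}
Put $g_k(y)=y\int_1^yb_k(\tau)\tau^{-2}d\tau$. This function is affine for large $y$, and $yg_k'-g_k=b_k$. By \eqref{e3},
\[
\frac d{dt}\int_\Om rg_k(y)dx=-\int_\Om h_k\div w\,dx-\int_\Om b_k(y)(w\cdot\na r+R_1)dx .
\]
The last term is $o(\eps^2)$ in $L^1(0,T)$, by \eqref{w0}. On $\{y^\ga\le k\}$ we have $g_k=g\le b_k^2$, by \eqref{g}. On the complement, $0\le g_k\le g\le Cy^\ga$, and by \eqref{tail} the integral of $y^\ga$ over this set, for $t\in I$, is at most $Ck^{-\theta/\ga}\eps^2$.

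Let $e(t)$ be the weak-$*$ limit of $\eps^{-2}\int rg(y)dx$. Then \eqref{damp} gives
\[
\int_0^T(-\psi'+\om_*\psi)e\,dt\le C(N_\infty-N_k)^{1/2}+Ck^{-\theta/\ga}\longrightarrow0\qquad\text{as }k\to\infty .
\]
Thus $e'+\om_*e\le0$ in $\mathcal D'(0,T)$. By \eqref{gron}, $e\le C$ on $(0,1)$ with $C$ independent of $T$. Hence $e(t)\le Ce^{-\om_*t}$ for a.e. $t$. Finally, by \eqref{gron} and \eqref{w0},
\[
\limsup_n\frac{\E(T)}{\eps^2}\le C\limsup_n\int_{T-1}^T\frac{\E(t)}{\eps^2}dt\le C\int_{T-1}^Te(t)dt\le C_0e^{-\om_*T},
\]
again with constants independent of $T$. This proves Lemma \ref{defect} and Theorem \ref{Th1}. \qed

\section{Proof of Theorem \ref{Th2}}

From now on we assume \eqref{static}. Then
\[
\cA(q,v)=\big(-\div(\rho_sv),\ -\na(H''(\rho_s)q)-\rho_s^{-1}Lv\big).
\]

\begin{lemma}\label{reg}
We have $\sigma_0>0$. If $\Re z>-\ga\om_*$, $Y\in D(\cA)$ and $(z-\cA)Y\in C^\infty(\overline\Om)$, then $Y\in C^\infty(\overline\Om)$. For such $z$, the generalized eigenfunctions of $\cA$ and of $\cA^*$ are smooth.
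\end{lemma}

\pf For an eigenfunction $(q,v)$ we have $\Re z\,\|(q,v)\|^2=-a(v,\bar v)$. If $v=0$, then $H''(\rho_s)q$ is constant, and so $q=0$ because its mean vanishes. Thus every eigenvalue has negative real part, and $\sigma_0>0$ by Lemma \ref{semi}.

Suppose that $Y=(q,v)\in H^k\times H^{k+1}$, which is true for $k=0$. The second equation gives $v-\cT_0(P'(\rho_s)q)\in H^{k+2}$. The first equation then gives $zq+\rho_s\cC(P'(\rho_s)q)\in H^{k+1}$. Apply $I-\cQ$ and $\cQ$, and use Lemma \ref{cos}$(i)$. We find
\[
(z+\ga P_s/\nu)(I-\cQ)q\in H^{k+1},\qquad(z+\ga P_s/\nu')\cQ q\in H^{k+1}.
\]
The first coefficient does not vanish in $\overline\Om$. The second does not vanish near $\pa\Om$, and $\cQ q$ is smooth in the interior. Hence $q\in H^{k+1}$ and $v\in H^{k+2}$. Induction gives smoothness.

Finally, let $\mathcal J(q,v)=(-q,v)$. Integration by parts shows that $\mathcal J\cA$ is symmetric. So $\mathcal J\cA\mathcal J\subset\cA^*$, and equality holds because both are generators. \qed

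If $\Lambda$ is empty, Theorem \ref{Th2} follows from Theorem \ref{Th1}$(i)$ and Lemma \ref{known}. So assume $\Lambda\ne\emptyset$, and put $\sigma=\sigma_0/2$.

We first construct the flows \eqref{flow}. For $Y=(q,v)$, the residual of $(\rho_s,0)+Y$ is $Y_t-\cA Y-\cN(Y)$, where
\[
\cN(Y)=\Big(-\div(qv),\ -v\cdot\na v-\na\big(H'(\rho_s+q)-H'(\rho_s)-H''(\rho_s)q\big)+\frac{q\,Lv}{\rho_s(\rho_s+q)}\Big).
\]
By an \emph{expansion} we mean a real finite sum $\sum_{z\in\Lambda^\#}e^{zt}Y_z(t)$, where each $Y_z$ is a polynomial in $t$ with smooth coefficients in the complexification of $\cH$. For an expansion $Y$, insert $Y$ into the Taylor series of $\cN$ and keep the finitely many terms whose exponent has real part above $-\om_*/2$. Call the result $[\cN(Y)]$.

The operator $\pa_t-\cA$ has a linear right inverse $\mathcal I$ on expansions which preserves each exponent. To see this, let $\Pi_z$ be the spectral projection at $z$, which is zero if $z\notin\Lambda$. For a polynomial $\mathsf p$ set
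\[
\mathcal I(e^{zt}\mathsf p)=e^{zt}\sum_{j\ge0}(-1)^j(z-\cA)^{-j-1}(I-\Pi_z)\mathsf p^{(j)}(t)+e^{zt}\int_0^te^{(t-\tau)(\cA-z)}\Pi_z\mathsf p(\tau)d\tau .
\]
By Lemma \ref{reg}, the coefficients are smooth and belong to $D(\cA)$. For $\xi\in\cH_\Lambda$, define $Y^\xi$ by
\begin{equation}\label{Y}
Y^\xi=S(t)\xi+\mathcal I[\cN(Y^\xi)],\qquad(r_\xi,U_\xi)=(\rho_s,0)+Y^\xi .
\end{equation}
Since $\cN$ is at least quadratic, the term of $[\cN(Y)]$ with exponent $z$ involves only exponents of $Y$ whose real part is at least $\Re z+\sigma_0$. So \eqref{Y} is a finite triangular system. It has a unique solution, whose coefficients are polynomials in $\xi$ without constant term. We record three consequences.

\smallskip
(a) For small $\xi$ and any $\beta'<\om_*/2$, the pair $(r_\xi,U_\xi)$ is a comparison flow with
\[
\eta(t)\le C\|\xi\|e^{-\sigma t},\qquad R(t)\le C\|\xi\|e^{-\beta't}.
\]

(b) Suppose that $\zeta\in\cH_\Lambda$ has components only at eigenvalues with $\Re z\le-\al$. By induction along the triangular system, $Y^{\xi+\zeta}-Y^\xi-S(t)\zeta$ contains only exponents with $\Re z\le-\al-\sigma_0$.

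(c) A time translate $Y$ of $Y^\xi$ equals $Y^{\xi'}$ for some $\xi'$. Indeed, $Y-\mathcal I[\cN(Y)]$ is an expansion which solves the linear equation, so it has the form $S(t)\xi'$.

\smallskip
We now prove \eqref{unif}. Take $\beta<\beta'<\om_*/2$, with $\beta$ so close to $\om_*/2$ that $2\beta\ge\om$ and $\Re z>-\beta$ on $\Lambda^\#$. Let $\eps^2=\E_s(0)$ be small. Write $\E_\xi$, $X_\xi$, $Z_\xi$ for the quantities relative to $(r_\xi,U_\xi)$. Consider the statement
\begin{equation}\label{ind}
\text{there is $\xi$ with }\|\xi\|\le C\eps\text{ and }\E_\xi(t)\le C\eps^2e^{-2\al t}\text{ for all }t\ge0 .
\end{equation}
By Theorem \ref{Th1}$(i)$, it holds for $\al=\sigma$ with $\xi=0$. We show that if it holds for some $\al\in[\sigma,\beta)$, then it holds for $\al'=\min\{\al+\sigma/2,\beta\}$. Finitely many such steps give \eqref{unif}.

Let $\Pi$ be the spectral projection onto $\cH_\Lambda$. It is given by pairing with smooth generalized eigenfunctions $\Psi=(\psi,\Phi)$ of $\cA^*$, so it extends to $L^1$. Test \eqref{e1} by $H''(\rho_s)\psi$ and \eqref{e2} by $\Phi$. The principal terms add up to
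\[
\int_\Om\Big[(\rho-r)H''(\rho_s)\div(\rho_s\Phi)+\rho w\cdot\big(\na(H''(\rho_s)\psi)-\rho_s^{-1}L\Phi\big)\Big]dx=\langle X_\xi,\cA^*\Psi\rangle .
\]
The viscous term leaves the error $\int(\rho/\rho_s-1)w\cdot L\Phi\,dx$, which is at most $C(\sqrt{\E_\xi}+\eta)D$ by \eqref{coer}. All other errors are bounded by $C(\E_\xi+\eta\sqrt{\E_\xi}+R)$. Therefore $\mathsf x=\Pi X_\xi$ satisfies
\[
\mathsf x'=\cA\mathsf x+\mathsf e,\qquad\|\mathsf e\|\le C(\sqrt{\E_\xi}+\eta)(\sqrt{\E_\xi}+D)+CR .
\]
By \eqref{ind}, \eqref{gron} and (a),
\[
\int_t^{t+1}\|\mathsf e\|d\tau\le C\eps e^{-\al''t},\qquad\al''=\min\{\al+\sigma,\beta'\}>\al' .
\]
Let $\Pi'$ be the part of $\Pi$ belonging to $\{\Re z\ge-\al'\}$, and set
\[
\zeta=\Pi'\mathsf x(0)+\int_0^\infty e^{-\tau\cA}\Pi'\mathsf e(\tau)d\tau .
\]
The integral converges, and $\|\zeta\|\le C\eps$. Use Duhamel's formula from $t=\infty$ on the range of $\Pi'$, and from $t=0$ on the range of $\Pi-\Pi'$. This gives
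\begin{equation}\label{xz}
\|\mathsf x(t)-S(t)\zeta\|\le C\eps e^{-\al't}.
\end{equation}
Since $\|\mathsf x(t)\|\le C\eps e^{-\al t}$, the vector $\zeta$ has components only at eigenvalues with $\Re z\le-\al$.

Put $\xi'=\xi+\zeta$. By (b), uniformly in $x$,
\[
Y^{\xi'}-Y^\xi=S(t)\zeta+O(\eps e^{-(\al+\sigma)t})=O(\eps e^{-(\al-\sigma/4)t}).
\]
We use the identity
\begin{equation}\label{three}
G(\rho,r')=G(\rho,r)+G(r,r')+(H'(r)-H'(r'))(\rho-r)
\end{equation}
and its analogue for the kinetic energy. They give $\E_{\xi'}\le C\eps^2e^{-2(\al-\sigma/4)t}$. Moreover,
\[
X_{\xi'}=X_\xi-\big(r_{\xi'}-r_\xi,\ (\rho/\rho_s)(U_{\xi'}-U_\xi)\big),\qquad\|\rho-\rho_s\|_1\le C\eps e^{-\sigma t}.
\]
Together with \eqref{xz} and \eqref{XZ}, these estimates yield
\[
\|\Pi X_{\xi'}(t)\|+\|\Pi Z_{\xi'}(t)\|\le C\eps e^{-\al't}.
\]
Now apply \eqref{A} with $\al_\pm=-\beta$ on the intervals $[jT,(j+1)T]$. For small $\eps$ we get
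\[
\E_{\xi'}((j+1)T)\le\tfrac12e^{-2\beta T}\E_{\xi'}(jT)+C\eps^2e^{-2\al'jT}.
\]
Since $\al'\le\beta$, iteration and \eqref{gron} give \eqref{ind} with $\al'$ and $\xi'$. This proves \eqref{unif}.

For an arbitrary solution, Lemma \ref{known} provides $t_0$ with $\E_s(t_0)\le\eps_0^2$. Starting from $t_0$ and using (c), we find $\xi$ with $\E_\xi=O(e^{-2\beta t})$.

Suppose that $\xi'$ has the same property. Then $r_\xi-r_{\xi'}$ and $\rho(U_\xi-U_{\xi'})$ are $O(e^{-\beta t})$ in $L^1$. Since $\rho\to\rho_s$ in $L^1$ and $Y^\xi-Y^{\xi'}$ takes values in a finite-dimensional space, $Y^\xi-Y^{\xi'}=O(e^{-\beta t})$. All its exponents have real part above $-\beta$, so it vanishes. By \eqref{Y}, $\xi=\xi'$. Thus $\xi$ is unique and does not depend on $\beta$, which proves \eqref{exp}.

Finally, let $\xi\ne0$. The Jordan form gives $\|S(t)\xi\|\asymp t^ke^{t\Re z}$, where $z$ has the largest real part among the eigenvalues present in $\xi$. By (b), $Y^\xi=S(t)\xi+o(\|S(t)\xi\|)$. By \eqref{exp}, $\E_\xi=o(\|S(t)\xi\|^2)$. Now \eqref{three} and Taylor's formula give \eqref{equiv}. \qed

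\section{Proof of Theorem \ref{Th3}}

Since $\om>\om^*$, there is a ball $B\Subset\Om$, with center $x_0$, such that $P_s<\nu\om$ on $\overline B$. Let $\chi\in C_c^\infty(\R^3)$ satisfy $0\le\chi\le1$ and $\chi=1$ on the unit ball. Take
\[
\rho_0(x)=c_\delta\rho_s(x)\Big(1-\chi\Big(\frac{x-x_0}\delta\Big)\Big),\qquad m_0=0,
\]
where $c_\delta=1+O(\delta^3)$ restores the mass. Then $\eps^2=\E_s(0)\asymp\delta^3$.

We use two comparison flows: $(\rho_s,0)$, and the flow $(r_\xi,U_\xi)$ of Theorem \ref{Th2}. In both cases $\int_0^\infty\eta\,dt+\sup\eta\le C\eps$. Let $\phi$ solve $\phi_t+U\cdot\na\phi=0$, starting from a fixed cut-off function in $C_c^\infty(B)$ that has values in $[0,1]$ and equals one near $x_0$. For small $\eps$ and all $t$, the function $\phi$ is supported in $B$, its gradient is uniformly bounded, and $P(r)\le\nu\om$ on $B$. Put
\[
h=\phi r1_{\{\rho=0\}},\qquad V(t)=\int_\Om h\,dx,\qquad\text{so that }V(0)\ge c\eps^2 .
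\]
By \eqref{e3},
\[
h_t+\div(hu)=\Sigma:=1_{\{\rho=0\}}\big(\div(\phi rw)+\phi R_1\big).
\]
In particular $V$ has an absolutely continuous representative with the above initial value. By \eqref{coer},
\[
\|h\|_p\le C\E^{1/p},\qquad\|\Sigma\|_{6/5}\le C\E^{1/3}(D+R),\qquad\|\Sigma\|_2\le C(D+R).
\]
Write $\mathcal R=\E^{1/3}(\E+D^2+R^2)$. Since $\int_{\{\rho=0\}}|w|dx\le C\E^{5/6}D$,
\[
V'=\int_\Om h\div w\,dx+O(\mathcal R)=a(w,\cT_0h)+O(\mathcal R).
\]
Apply Lemma \ref{test} with $\cT=\cT_0$. Using $\|\cT_0h\|_2\le C\|h\|_{6/5}$ and $1/\tg+1/p_1=5/6$, we get
\[
|I_0|\le C\E^{4/3},\qquad|I_1|+|I_2|+|I_3|+|I_4|\le C\mathcal R .
\]
Since $P(\rho)h=0$, Lemma \ref{cos}$(iii)$ gives
\[
\int_\Om(P(\rho)-P(r))\,\cC h\,dx=-\frac1\nu\int_\Om P(r)h\,dx+O(\E^{3/2})\ge-\om V-C\mathcal R .
\]
Therefore $(V+I_0)'+\om(V+I_0)\ge-C\mathcal R$. Integrating, we find for a.e. $t$
\begin{equation}\label{V}
V(t)\ge e^{-\om t}\Big(c\eps^2-C\eps^{8/3}-C\int_0^te^{\om\tau}\mathcal R(\tau)d\tau\Big)-C\E(t)^{4/3}.
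\end{equation}

For the first comparison flow, $R=0$, and \eqref{REI} gives $\E(t)+\mu\int_0^tD^2d\tau\le\eps^2$. Then \eqref{V} implies \eqref{vac1}.

If $\om<\frac43\om_*$, choose $\om_1\in(\frac34\om,\om_*)$ and use the second comparison flow. By \eqref{unif}, \eqref{gron} and property (a) of Section 4,
\[
\E(t)+R(t)^2+\int_t^{t+1}D^2d\tau\le C\eps^2e^{-\om_1t}.
\]
Hence $\int_0^\infty e^{\om\tau}\mathcal R\,d\tau\le C\eps^{8/3}$ and $\E(t)^{4/3}\le C\eps^{8/3}e^{-\om t}$. So \eqref{V} gives \eqref{vac2} for small $\eps$. \qed

\appendix
\section{Appendix}

We show that both regimes mentioned in the Introduction occur in every domain. Let $F=0$, so that $\rho_s$ and $P_s$ are constants. For $z\ne0$, the equation $(z-\cA)(q,v)=(0,\Phi)$ can be written as
\begin{equation}\label{St}
\rho_szv-\mu\Delta v+\na\pi=\rho_s\Phi,\qquad\div v=-\tau\pi,\qquad\tau=\frac z{\ga P_s+(\mu+\lambda)z},
\end{equation}
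provided the denominator is not zero. Here $\pi=P'(\rho_s)q-(\mu+\lambda)\div v$ has mean zero. For $\tau=0$ this is the Stokes resolvent problem. It defines an isomorphism from $H_0^1\times L^2/\R$ onto its dual unless $z$ is one of the numbers $z_j=-\mu\Lambda_j/\rho_s$, where $\Lambda_j$ are the Stokes eigenvalues.

\medskip
\noindent{\it Low Mach number.}
Let $A\to\infty$ with the other parameters fixed. Then $\om_*\to\infty$, and $\tau\to0$ locally uniformly in $z$. Let $\Phi$ be a Stokes eigenfunction for $\Lambda_j$. On a small circle around $z_j$, the solution $v$ of \eqref{St} converges uniformly to $\Phi/(z-z_j)$. Its contour integral is therefore nonzero for large $A$, and $\cA$ has an eigenvalue inside the circle. Thus $2\sigma_0<\om_*$ for large $A$, and the number of elements of $\Lambda$ tends to infinity. By Theorems \ref{Th2} and \ref{Th1}$(iv)$, every weak solution decays at each rate below $2\sigma_0$, and the exponent $2\sigma_0$ is attained.

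\medskip
\noindent{\it Large bulk viscosity.}
Let $\lambda\to\infty$ with the other parameters fixed, so that $\om_*/\om^*\to1$ and $\om^*\to0$. Let $z$ be an eigenvalue with $\Re z>-\ga\om_*$, and $(q,v)$ an eigenfunction. Then
\[
\rho_sz^2\|v\|_2^2+z\,a(v,\bar v)+\ga P_s\|\div v\|_2^2=0 .
\]
If $z$ were not real, this would give $-\Re z=a(v,\bar v)/(2\rho_s\|v\|_2^2)\ge c$, with $c>0$ independent of $\lambda$. That is impossible for large $\lambda$. So $z$ is real, negative and small. The Stokes resolvent is uniformly bounded near $z=0$, so a nontrivial solution of \eqref{St} with $\Phi=0$ requires $|\tau|\ge c$. This means $|z|\ge\ga P_s/(\mu+\lambda+c^{-1})$. Consequently
\[
2\sigma_0\ge(2\ga-o(1))\,\om^*\qquad\text{as }\lambda\to\infty .
\]
In this regime the energy of the linearized system decays at every rate below $(2\ga-o(1))\om^*$. In contrast, by \eqref{vac2}, for each $\om>\om^*$ there are smooth data of arbitrarily small energy for which no weak solution of \eqref{NS} decays faster than $e^{-\om t}$.

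\begin{thebibliography}{99}
\bibitem{B} Bogovskii, M. E. Solution of some vector analysis problems connected with operators div and grad. Trudy Sem. S. L. Soboleva {\bf 80} (1980), 5--40.
\bibitem{CJN} Chang, T., Jin, B. J., Novotn\'y, A. Compressible Navier-Stokes system with general inflow-outflow boundary data. SIAM J. Math. Anal. {\bf 51} (2019), 1238--1278.
\bibitem{Cr} Crouzeix, M. On an operator related to the convergence of Uzawa's algorithm for the Stokes equation. In: Computational Science for the 21st Century, Wiley, 1997, 242--249.
\bibitem{EN} Engel, K.-J., Nagel, R. One-Parameter Semigroups for Linear Evolution Equations. Springer, 2000.
\bibitem{FZZ} Fang, D. Y., Zi, R. Z., Zhang, T. Decay estimates for isentropic compressible Navier-Stokes equations in bounded domain. J. Math. Anal. Appl. {\bf 386} (2012), 939--947.
\bibitem{FJN} Feireisl, E., Jin, B. J., Novotn\'y, A. Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier-Stokes system. J. Math. Fluid Mech. {\bf 14} (2012), 717--730.
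\bibitem{FNP} Feireisl, E., Novotn\'y, A., Petzeltov\'a, H. On the existence of globally defined weak solutions to the Navier-Stokes equations. J. Math. Fluid Mech. {\bf 3} (2001), 358--392.
\bibitem{FP1} Feireisl, E., Petzeltov\'a, H. Large-time behaviour of solutions to the Navier-Stokes equations of compressible flow. Arch. Ration. Mech. Anal. {\bf 150} (1999), 77--96.
\bibitem{FP2} Feireisl, E., Petzeltov\'a, H. Asymptotic compactness of global trajectories generated by the Navier-Stokes equations of a compressible fluid. J. Differential Equations {\bf 173} (2001), 390--409.
\bibitem{FS1} Foias, C., Saut, J.-C. Asymptotic behavior, as $t\to+\infty$, of solutions of Navier-Stokes equations and nonlinear spectral manifolds. Indiana Univ. Math. J. {\bf 33} (1984), 459--477.
\bibitem{FS2} Foias, C., Saut, J.-C. Linearization and normal form of the Navier-Stokes equations with potential forces. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 4} (1987), 1--47.
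\bibitem{GA} Galdi, G. P. An Introduction to the Mathematical Theory of the Navier-Stokes Equations, I. Springer, 1994.
\bibitem{He} Hennion, H. Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens. Proc. Amer. Math. Soc. {\bf 118} (1993), 627--634.
\bibitem{H} Hoff, D. Global solutions of the Navier-Stokes equations for multidimensional compressible flow with discontinuous initial data. J. Differential Equations {\bf 120} (1995), 215--254.
\bibitem{HPZ} Hong, G., Peng, H., Zhu, C. Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier-Stokes system on tori for $\ga>4/3$. arXiv:2611.25843.
\bibitem{KN} Kagei, Y., Nishida, T. Instability of plane Poiseuille flow in viscous compressible gas. J. Math. Fluid Mech. {\bf 17} (2015), 129--143.
\bibitem{KPX} Kang, L., Peng, Y., Xiong, C. Nonlinearly exponential stability for Lions-Feireisl's weak solutions to the barotropic compressible Navier-Stokes equations with large potential external forces. arXiv:2506.23807.
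\bibitem{Le} Lebeau, G. \'Equation des ondes amorties. In: Algebraic and Geometric Methods in Mathematical Physics, Kluwer, 1996, 73--109.
\bibitem{Lev} Levitin, M. R. Vibrations of a viscous compressible fluid in bounded domains: spectral properties and asymptotics. Asymptotic Anal. {\bf 7} (1993), 15--35.
\bibitem{L} Lions, P.-L. Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models. Oxford University Press, 1998.
\bibitem{LZ} Liu, Y., Zhang, P. Compactness from fractional momentum bounds and weak solutions of the compressible Navier-Stokes equations. arXiv:2611.27830.
\bibitem{MN} Matsumura, A., Nishida, T. Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids. Comm. Math. Phys. {\bf 89} (1983), 445--464.
\bibitem{MP} Matsumura, A., Padula, M. Stability of stationary flow of compressible fluids subject to large external potential forces. Stability Appl. Anal. Contin. Media {\bf 2} (1992), 183--202.
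\bibitem{Mi} Mikhlin, S. G. The spectrum of a family of operators in the theory of elasticity. Russian Math. Surveys {\bf 28} (1973), no. 3, 45--88.
\bibitem{NS} Novotn\'y, A., Stra\v skraba, I. Introduction to the Mathematical Theory of Compressible Flow. Oxford University Press, 2004.
\bibitem{P} Padula, M. On the exponential stability of the rest state of a viscous compressible fluid. J. Math. Fluid Mech. {\bf 1} (1999), 62--77.
\bibitem{PS} Peng, Y.-F., Shi, X. Exponential decay for Lions-Feireisl's weak solutions to the barotropic compressible Navier-Stokes equations in 3D bounded domains. arXiv:1805.06352.
\bibitem{Sa} Sattinger, D. H. The mathematical problem of hydrodynamic stability. J. Math. Mech. {\bf 19} (1970), 797--817.
\bibitem{SX} Song, X., Xiong, C. Uniform exponential stability for finite energy weak solutions to the barotropic compressible Navier-Stokes equations with large potential external forces. arXiv:2610.35320.
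\bibitem{V} Valli, A. Periodic and stationary solutions for compressible Navier-Stokes equations via a stability method. Ann. Scuola Norm. Sup. Pisa Cl. Sci. {\bf 10} (1983), 607--647.
\bibitem{Y} Yudovich, V. I. The Linearization Method in Hydrodynamical Stability Theory. American Mathematical Society, 1989.
\end{thebibliography}
\end{document}
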